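\documentclass[11pt]{article}
\usepackage{amssymb, amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{center}
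{\bf\Large Free Gibbs laws beyond the free group factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
By a free Gibbs law we mean a tracial noncommutative distribution that solves the Schwinger--Dyson equation of a polynomial potential. At such a law, the infinitesimal effect of adding free semicircular noise is reproduced by a derivation. Guionnet and Shlyakhtenko proved that the law generates a free group factor when the potential is close to quadratic, which is the perturbative case of a conjecture of Voiculescu. We show that the statement fails for solutions of the Schwinger--Dyson equation with a general potential. To every finitely presented group with property (T) we attach a quartic potential, and to every residually finite quotient $\Lambda$ of the group we attach a free Gibbs law for this potential. The law has finite free entropy, and its von Neumann algebra contains $L(\Lambda)$. It follows that a single quartic potential has continuum many free Gibbs laws whose factors are pairwise not stably isomorphic, and none of which embeds into a free group factor. We also prove that a free Gibbs law need not be Connes embeddable: its energy can be strictly lower than that of every tuple of matrices of every size.
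\end{abstract}

\section{Introduction}

\subsection{The framework of the paper}

Let $\bC\langle X_1,\ldots,X_n\rangle$ be the $*$-algebra of polynomials in $n$ noncommuting selfadjoint indeterminates. A {\em law} is a unital, positive, tracial functional $\varphi$ on it such that $|\varphi(w)|\le R^{\deg w}$ for some $R$ and all monomials $w$. Its GNS construction gives a tracial von Neumann algebra $W^*(\varphi)$. On a monomial $w$, the free difference quotients and the cyclic derivatives are
\[
\partial_i w=\sum_{w=AX_iB}A\otimes B,\qquad \cD_i w=\sum_{w=AX_iB}BA .
\]
The subject of this paper is the {\em Schwinger--Dyson equation} of a selfadjoint polynomial $V$,
\begin{equation}\label{eqn:SD}
\varphi(P\cdot \cD_iV)=(\varphi\otimes\varphi)(\partial_iP)\qquad\text{for all polynomials $P$ and all } 1\le i\le n .
\end{equation}
One is led to it along three different roads.

(a) In infinitesimal free probability a law $\varphi$ is accompanied by a second functional $\varphi'$, which records a first order variation of $\varphi$. F\'evrier and Nica \cite{FN2010} call $\varphi'$ a {\em soul companion} of $\varphi$, and study two recipes for producing one. The first, which comes from \cite{BS2012}, is to differentiate a family of laws $\varphi_t$ at $t=0$. The second is to put $\varphi'=\varphi\circ D$ for a derivation $D$. The first recipe is available for every deformation of $\varphi$, while the second describes a change of variables inside the given algebra. If (\ref{eqn:SD}) holds, then the most basic deformation, the addition of free semicircular noise, is also given by the second recipe (Proposition \ref{prop:soul}).

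(b) Equation (\ref{eqn:SD}) is the large $N$ form of integration by parts for the matrix model with density proportional to $\exp(-N\Tr V)$; see \cite{GM2006,GM2022}. The ``bootstrap'' approach to matrix models \cite{AK2017,KZ2022} studies them through (\ref{eqn:SD}) and positivity.

(c) A law of finite free entropy $\chi$ satisfies (\ref{eqn:SD}) exactly when it is a critical point of $\chi(\varphi)-\varphi(V)$ under polynomial changes of variables \cite{V2002}.

\begin{definition}\label{def:gibbs}
$1^o$ A {\em free Gibbs law} with potential $V$ is a law satisfying (\ref{eqn:SD}).

$2^o$ A law is {\em Connes embeddable} if it is a pointwise limit of laws $P\mapsto\tr P(A_1,\ldots,A_n)$, where the $A_i$ are selfadjoint matrices of uniformly bounded norm and $\tr$ is the normalized trace.
\end{definition}

When $V$ is a small perturbation of $\frac12\sum X_i^2$, equation (\ref{eqn:SD}) has a unique solution with a prescribed norm bound, and it is a limit of matrix laws \cite{GM2006}. Guionnet and Shlyakhtenko \cite{GS2014} proved that this solution is the image of a free semicircular system under an invertible change of variables, so that $W^*(\varphi)\cong L(\mathbb F_n)$. They present this as a partial answer to a conjecture of Voiculescu \cite[p.~240]{V2006}, in which the perturbation is not assumed small. Their theorem was extended to certain convex potentials in \cite{DGS2021}; see also \cite{JLS2022}.

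For arbitrary $V$ and $n\ge2$, the known results also point towards the free group factors. The algebra $W^*(\varphi)$ is a II$_1$ factor without property $\Gamma$ \cite{D2010}, and if $\varphi$ is Connes embeddable then its free entropy dimension is $n$ \cite{D2014}. Two questions thus arise. Does a free Gibbs law always generate a free group factor? Is it at least Connes embeddable? We answer both in the negative.

Some authors, for instance in \cite{JLS2022}, reserve the name ``free Gibbs law'' for the global maximizers of $\chi(\varphi)-\varphi(V)$. Our results concern solutions of (\ref{eqn:SD}). They disprove Voiculescu's conjecture for critical points, including critical points of finite entropy. They do not decide it for global maximizers.

\subsection{Free Gibbs laws from groups with property (T)}

By introducing generators for inverses and for initial segments of relators, every finitely presented group can be written as
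\begin{equation}\label{eqn:pres}
\Gamma=\langle\, S\mid ab=c\ \text{ for }(a,b,c)\in\cR\,\rangle ,
\end{equation}
with $S$ finite and nonempty and $\cR\subseteq S^3$. We take $n=2|S|$ selfadjoint indeterminates, and use them as the real and imaginary parts of variables $Z_a$, $a\in S$. The potential attached to (\ref{eqn:pres}) is
\begin{equation}\label{eqn:pot}
V_\Gamma=\sum_{a\in S}(Z_a^*Z_a-1)^2+\sum_{(a,b,c)\in\cR}(Z_aZ_b-Z_c)^*(Z_aZ_b-Z_c).
\end{equation}
It has degree four, and its matrix integrals converge.

\begin{theorem}\label{thm:A}
Suppose that the group (\ref{eqn:pres}) has property (T). There is $\beta_0$ such that for every $\beta\ge\beta_0$ and every residually finite quotient $\Lambda$ of $\Gamma$, there exists a free Gibbs law $\varphi$ with potential $\beta V_\Gamma$ for which:

\noindent
(1) $W^*(\varphi)$ is a II$_1$ factor containing a trace-preserving copy of $L(\Lambda)$.

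\noindent
(2) $\varphi$ is Connes embeddable, and $\chi(\varphi)>-\infty$.
\end{theorem}

The variables $Z_a$ satisfy the relations of $\Gamma$ only approximately. Nevertheless an exact representation of $\Gamma$ can be recovered from them, and it remembers the quotient $\Lambda$, although the potential does not depend on $\Lambda$.

\begin{corollary}\label{cor:A}
$1^o$ There is a quartic potential with a free Gibbs law of finite entropy whose factor is not solid, does not have the Haagerup property, and does not embed into any interpolated free group factor.

$2^o$ There is a quartic potential with continuum many free Gibbs laws of finite entropy whose factors are pairwise not stably isomorphic. None of these factors embeds into an interpolated free group factor.
\end{corollary}

In particular, these laws are not images of a free semicircular system under any change of variables, even a non-invertible one that is defined only at the level of von Neumann algebras.

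The proof of Theorem \ref{thm:A} starts from an observation of Eguchi and Kawai \cite{EK1982}: at large $N$, a translation invariant lattice gauge theory solves the loop equations of a model with a single site. Our lattices are the Cayley graphs of the finite quotients of $\Gamma$. We fix the gauge in the manner of Faddeev and Popov \cite{FP1967}. Property (T) then makes the action convex near the trivial connection, uniformly in the lattice, and convexity keeps the matrices in that region, much as in \cite{GM2006}. Property (T) is used a second time, in the spirit of Weil's local rigidity theorem \cite{W1964}, to show that the trivial connection belongs to the algebra generated by the $Z_a$.

\subsection{Free Gibbs laws without matrix approximations}

Our second theorem shows that positivity and the Schwinger--Dyson equation do not force a law to come from matrices.

\begin{theorem}\label{thm:B}
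There exist $n$, a potential of the form
\[
V=c\,(X_1^d+\cdots+X_n^d)+(\text{terms of degree}<d),\qquad c>0,\quad d\text{ even},
\]
and a free Gibbs law $\varphi$ with potential $V$, such that
\begin{equation}\label{eqn:gap}
\varphi(V)<\inf\bigl\{\tr V(A_1,\ldots,A_n)\mid N\ge1,\ A_i=A_i^*\in M_N(\bC)\bigr\}.
\end{equation}
In particular, $\varphi$ is not Connes embeddable.
\end{theorem}

Laws that are not Connes embeddable exist by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of \cite{JNVWY2020}. Adding a little semicircular noise to one of them gives a non-embeddable law with finite free Fisher information, but it gives no reason for the conjugate variables to be polynomials. The usual existence proofs for (\ref{eqn:SD}) go through matrices, and can only produce embeddable laws. We obtain Theorem \ref{thm:B} by a computability argument of the kind used in \cite{FNT2014,JNVWY2020,GH2024}.

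\subsection{Outline of the rest of the paper}

Section 2 records some general properties of free Gibbs laws. Section 3 contains the two consequences of property (T) that we need. In Section 4 we analyze the block matrix model of a finite quotient of $\Gamma$. In Section 5 we deduce Theorem \ref{thm:A} and Corollary \ref{cor:A}. Section 6, which is independent of Sections 3--5, proves Theorem \ref{thm:B}.

\section{Basic properties of free Gibbs laws}

We begin with the statement announced in (a) of subsection 1.1.

\begin{proposition}\label{prop:soul}
Let $(x_i)$ have a free Gibbs law $\varphi$ with potential $V$, and let $(s_i)$ be a standard semicircular system free from $(x_i)$. Let $\varphi_t$ be the law of $(x_i+\sqrt t\,s_i)$. Then the derivative of $\varphi_t$ at $t=0$ is $\varphi\circ D$, where $D$ is the derivation with $D(X_i)=\frac12\cD_iV$.
\end{proposition}

\begin{proof}
Expand $\varphi_t(w)$ for a monomial $w$. Terms with an odd number of $s_i$'s vanish. By freeness, the coefficient of $t$ is
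\[
\sum_i\sum_{w=AX_iBX_iC}\varphi(B)\varphi(AC)=\frac12\sum_i(\varphi\otimes\varphi)(\partial_i\cD_iw).
\]
By (\ref{eqn:SD}) and traciality this is $\frac12\sum_i\varphi(\cD_iw\cdot\cD_iV)=\varphi(Dw)$.
\end{proof}

\begin{remark}\label{rem:basic}
$1^o$ For fixed $V$ and $R$, both the set of free Gibbs laws and the set of Connes embeddable laws are closed under pointwise limits.

$2^o$ Equation (\ref{eqn:SD}) says that the $\cD_iV$ are the conjugate variables of the $X_i$. Hence the free Fisher information is finite. By \cite{D2010}, $W^*(\varphi)$ is then a II$_1$ factor whenever $n\ge2$.

$3^o$ Suppose the indeterminates are paired into variables $Z_a$. Define $\partial_a$ and $\cD_a$ by singling out the occurrences of the letter $Z_a$, with $Z_a^*$ treated as a different letter. Then (\ref{eqn:SD}) is equivalent to
\begin{equation}\label{eqn:SDZ}
\varphi(P\cdot\cD_aV)=(\varphi\otimes\varphi)(\partial_aP)\qquad\text{for all $a$ and all $*$-monomials $P$.}
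\end{equation}
Indeed, the equations for the letters $Z_a^*$ follow from (\ref{eqn:SDZ}) by complex conjugation, and linear combinations of the two families give (\ref{eqn:SD}).
\end{remark}

Recall that $\chi(\varphi)$ is the infimum, over the pointwise neighbourhoods of $\varphi$, of
\[
\limsup_{N\to\infty}\Bigl(N^{-2}\log\operatorname{vol}(\mathcal O_N)+\frac n2\log N\Bigr).
\]
Here $\mathcal O_N$ is the set of $n$-tuples of selfadjoint $N\times N$ matrices, with a fixed large norm bound, whose law lies in the neighbourhood. The next proof uses the matrix Langevin dynamics, which is a familiar tool in this setting \cite{BiS2001,D2014}.

\begin{proposition}\label{prop:entropy}
A Connes embeddable free Gibbs law $\varphi$ has $\chi(\varphi)>-\infty$.
\end{proposition}

\begin{proof}
Along a sequence $N\to\infty$, choose tuples $A^{(N)}$ of norm at most $R$ whose laws converge to $\varphi$. Let $Y_1,\ldots,Y_n$ be independent Hermitian Brownian motions with $\bE\tr Y_i(t)^2=t$. Solve
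\[
dX_i=dY_i-\tfrac12\cD_iV(X)\,dt,\qquad X(0)=A^{(N)},
\]
and switch off the drift as soon as some $\|X_i\|$ reaches $R_1=R+1$. The drift is then bounded in operator norm, uniformly in $N$. So for a small fixed $T>0$, the probability that it is switched off before time $T$ tends to $0$.

For a monomial $w$ and a law $\psi$, put
\[
L_w(\psi)=\frac12\sum_i\bigl[(\psi\otimes\psi)(\partial_i\cD_iw)-\psi(\cD_iw\cdot\cD_iV)\bigr].
\]
Up to the switching time, It\^o's formula writes $\tr w(X(t))$ as its initial value, plus the integral of $L_w$ along the laws of $X$, plus a martingale of variance $O(N^{-2})$. Thus the random paths of laws are tight. Every limit path $(\psi_t)_{t\le T}$ consists of laws with bound $R_1$, and satisfies
\[
\psi_t(w)=\varphi(w)+\int_0^tL_w(\psi_s)\,ds .
\]

We claim that $\psi_t=\varphi$ if $T$ is small enough. Let $d=\deg V$, and put
\[
e_m(t)=\max_{\deg w\le m}(2R_1)^{-\deg w}|\psi_t(w)-\varphi(w)|\le2 .
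\]
By (\ref{eqn:SD}) we have $L_w(\varphi)=0$. For $w$ of degree $m$, the cyclic derivatives produce $m$ terms in all. For each of them, the sum produced by $\partial_i$ is bounded by a geometric series, because of the factor $2$ in the weights. Therefore
\[
e_m(t)\le Cm\int_0^te_{m+d}(s)\,ds,
\]
with $C$ independent of $m$. Iterating $k$ times gives
\[
e_m(t)\le \frac{2(Ct)^k}{k!}\,m(m+d)\cdots(m+(k-1)d).
\]
This tends to $0$ as $k\to\infty$ when $CdT<1$, which proves the claim.

It follows that $X(T)\in\mathcal O_N$ with probability tending to $1$, whatever the neighbourhood. By Girsanov's theorem, the distribution of $X(T)$ has relative entropy at most $C_1N^2$ with respect to that of $A^{(N)}+Y(T)$. The latter therefore gives $\mathcal O_N$ probability at least $e^{-C_2N^2}$, where $C_2$ does not depend on the neighbourhood. Its density is at most $(N/2\pi T)^{nN^2/2}$, so $\chi(\varphi)\ge\frac n2\log(2\pi T)-C_2$.
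\end{proof}

\section{Two consequences of property (T)}

\begin{notation}\label{not:cochains}
{\em In Sections 3 and 4 we fix a presentation (\ref{eqn:pres}) of a group $\Gamma$ with property (T).} The letter $C$ denotes constants that depend only on this presentation.

For an orthogonal representation $\sigma$ of $\Gamma$ on a real Hilbert space $\cH$, we define $d_0:\cH\to\cH^S$ and $d_1:\cH^S\to\cH^{\cR}$ by
\[
(d_0\xi)_a=\xi-\sigma_a\xi,\qquad (d_1y)_{(a,b,c)}=y_a+\sigma_ay_b-y_c .
\]
The adjoint of $d_0$ is $d_0^*y=\sum_a(y_a-\sigma_a^{-1}y_a)$.
\end{notation}

The following lemma is standard.

\begin{lemma}\label{lem:gap}
There is $\kappa\in(0,1]$ such that, for every orthogonal representation:

\noindent
(i) $\|d_0\xi\|\ge\kappa\|\xi\|$ for all $\xi$ orthogonal to the invariant vectors.

\noindent
(ii) $\|d_0^*y\|^2+\|d_1y\|^2\ge\kappa^2\|y\|^2$ for all $y\in\cH^S$.
\end{lemma}

\begin{proof}
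Statement (i) is the existence of a Kazhdan constant for $S$. If (ii) failed for every $\kappa$, an ultraproduct of representations would contain a unit vector $y$ with $d_0^*y=0$ and $d_1y=0$. The second equation says that the affine isometries $\xi\mapsto\sigma_a\xi+y_a$ satisfy the relations (\ref{eqn:pres}). By the Delorme--Guichardet theorem \cite[Theorem 2.12.4]{BHV2008}, they have a common fixed point $\xi$. Then $y=d_0\xi$, so $\|y\|^2=\langle d_0^*y,\xi\rangle=0$, a contradiction.
\end{proof}

\begin{definition}\label{def:aligned}
Let $(Z_a)_{a\in S}$ be elements of a tracial von Neumann algebra. Let $\pi$ be a homomorphism of $\Gamma$ into its unitary group, and write $\pi_a=\pi(a)$. We say that $\pi$ is {\em $\delta$-aligned} with $(Z_a)$ if $\|Z_a-\pi_a\|\le\delta$ for all $a$, and
\begin{equation}\label{eqn:gauge}
\sum_{a\in S}\bigl([Z_a,\pi_a^*]+[Z_a^*,\pi_a]\bigr)=0 .
\end{equation}
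\end{definition}

Equation (\ref{eqn:gauge}) says that $\pi$ is a critical point, among its unitary conjugates, of the squared $L^2$-distance to $(Z_a)$.

\begin{proposition}\label{prop:recover}
There is $\delta_0>0$, depending only on the presentation, such that the following holds. If $\pi$ is $\delta$-aligned with $(Z_a)$ for some $\delta\le\delta_0$, then $\pi(\Gamma)$ lies in the von Neumann algebra generated by the $Z_a$.
\end{proposition}

\begin{proof}
We first show that two homomorphisms $\pi,\pi'$ that are $\delta$-aligned with the same tuple are equal. Write $\pi_a'=(1+y_a)\pi_a$, so that $\|y_a\|\le2\delta$. Let $\Gamma$ act on the $L^2$-space of the algebra by $\sigma=\operatorname{Ad}\pi$.

Since $\pi_a'$ is unitary and $\pi'$ is a homomorphism, we have
\[
y_a+y_a^*=-y_ay_a^*,\qquad (d_1y)_{(a,b,c)}=-y_a\,\sigma_a(y_b).
\]
Hence $\|y+y^*\|_2$ and $\|d_1y\|_2$ are at most $C\delta\|y\|_2$. Subtracting the equations (\ref{eqn:gauge}) for $\pi'$ and $\pi$ gives
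\[
\sum_a\bigl([Z_a,\pi_a^*y_a^*]+[Z_a^*,y_a\pi_a]\bigr)=0 .
\]
Replacing $Z_a$ by $\pi_a$ changes the left-hand side by at most $C\delta\|y\|_2$ in $L^2$-norm, and turns it into $-d_0^*(y-y^*)$. Together with the bound on $y+y^*$, this yields $\|d_0^*y\|_2\le C\delta\|y\|_2$. Lemma \ref{lem:gap}(ii) now gives $\kappa\|y\|_2\le C\delta\|y\|_2$. So $y=0$ when $\delta$ is small enough.

Now let $(\cM,\tau)$ be the ambient algebra, and let $M\subseteq\cM$ be generated by the $Z_a$. In the amalgamated free product $\cM*_M\cM$, the two copies $\pi,\pi'$ of $\pi$ are $\delta$-aligned with the same tuple. They therefore coincide. If $E_M$ denotes the conditional expectation onto $M$, then
\[
1=\tau(\pi_a^*\pi_a')=\|E_M(\pi_a)\|_2^2,
\]
and so $\pi_a\in M$.
\end{proof}

\section{The block matrix model of a finite quotient}

\begin{notation}\label{not:model}
{\em In this section we also fix a finite quotient $G$ of $\Gamma$, of order $g$.} We work in $M_G(\bC)\otimes M_N(\bC)$, with matrix units $e_{x,y}$ in the first factor. Its unnormalized and normalized traces are $\Tr$ and $\tr$. Put
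\[
\pi_a=\sum_{x\in G}e_{x,xa}\otimes1 .
\]
These matrices define a representation $\pi$ of $\Gamma$, whose normalized character is the indicator function of $\ker(\Gamma\to G)$.

Let $\cA$ be the algebra of block diagonal matrices, on which $\Gamma$ acts by $\sigma=\operatorname{Ad}\pi$. We regard $E=\cA^S$ as a real Euclidean space with $\|v\|_2^2=\sum_a\Tr v_a^*v_a$, and we write $\|v\|=\max_a\|v_a\|$. For $v\in E$ we put
\[
Z_a=(1+v_a)\pi_a,\qquad H(v)=\beta N\Tr V_\Gamma(Z).
\]

The unitary group $\cU$ of $\cA$ acts on $E$ by affine isometries, through $Z_a\mapsto uZ_au^*$. This action preserves $H$. Let $\fu$ be the Lie algebra of $\cU$, and let $\cU_0=1\otimes U(N)$. Let $\fm\subseteq\fu$ be the orthogonal complement of the Lie algebra of $\cU_0$. Equivalently, $\fm$ is the complement of the $\sigma$-invariant vectors in $\fu$. The infinitesimal action of $\xi\in\fu$ at $v$ is $(d_0+L_v)\xi$, where
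\[
(L_v\xi)_a=\xi v_a-v_a\sigma_a(\xi).
\]

Finally, define $\iota:E\to\fm$ by $\iota(v)=d_0^*\bigl((v-v^*)/2\bigr)$, and put
\[
E_0=\ker\iota,\qquad \cB=\{v\in E_0\mid\|v\|\le\delta\},\qquad F(v)=\iota\circ(d_0+L_v):\fm\to\fm .
\]
The left-hand side of (\ref{eqn:gauge}) equals $2\iota(v)$. Thus $v\in\cB$ precisely when $\pi$ is $\delta$-aligned with $(Z_a)$.
\end{notation}

The constants in the next two lemmas do not depend on $G$ or $N$. This is what will allow us to keep the potential fixed while $G$ grows.

\begin{lemma}\label{lem:convex}
One can choose $\delta\in(0,\delta_0]$ and $\beta_1\ge1$, depending only on the presentation, such that the following hold for $\beta\ge\beta_1$.

\noindent
(i) On $\cB$ we have $\det F(v)>0$ and $\|F(v)^{-1}\|\le2\kappa^{-2}$.

\noindent
(ii) On $\cB$, the Hessian of $\Phi=H-\log\det F$ in the directions of $E_0$ is at least $m:=\kappa^2\beta N/2$.

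\noindent
(iii) $\|\nabla\Phi(0)\|_2\le CN\sqrt{gN}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gap}(i), $F(0)=d_0^*d_0\ge\kappa^2$ on $\fm$. Since $\|F(v)-F(0)\|\le C\|v\|$, statement (i) holds for small $\delta$.

Substituting in (\ref{eqn:pot}), we find
\[
\frac{H(v)}{\beta N}=\sum_a\|v_a+v_a^*+v_a^*v_a\|_2^2+\sum_{(a,b,c)\in\cR}\|(d_1v)_{(a,b,c)}+v_a\sigma_a(v_b)\|_2^2 .
\]
By H\"older's inequality, the second derivative of the right-hand side at $v\in\cB$ in a direction $w$ is at least
\[
2\|w+w^*\|_2^2+2\|d_1w\|_2^2-C\delta\|w\|_2^2 .
\]
Let $w\in E_0$, and write $w=h+k$ with $h$ Hermitian and $k$ anti-Hermitian. Then $d_0^*k=0$. The map $d_1$ preserves this orthogonal decomposition, so Lemma \ref{lem:gap}(ii) gives
\[
\|w+w^*\|_2^2+\|d_1w\|_2^2\ge4\|h\|_2^2+\kappa^2\|k\|_2^2\ge\kappa^2\|w\|_2^2 .
\]
After decreasing $\delta$, the Hessian of $H$ on $\cB$ is therefore at least $\kappa^2\beta N$.

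We turn to the determinant. An orthonormal basis $(\xi_j)$ of $\fu$ satisfies $\sum_j\xi_j^*\xi_j=\sum_j\xi_j\xi_j^*=N\cdot1$. Hence $L_w$, as a map between Euclidean spaces, has Hilbert--Schmidt norm at most $2\sqrt N\|w\|_2$. The map $F$ is affine in $v$, with derivative $F_w=\iota\circ L_w$ in the direction $w$. The first two derivatives of $\log\det F$ in this direction are the traces of
\[
F^{-1}F_w\qquad\text{and}\qquad -F^{-1}F_wF^{-1}F_w .
\]
The second trace is at most $CN\|w\|_2^2$ in absolute value, which proves (ii) for $\beta_1$ large. The first is at most $C\sqrt{N\dim\fm}\,\|w\|_2$. Since $\dim\fm\le gN^2$ and $\nabla H(0)=0$, this proves (iii).
\end{proof}

\begin{remark}\label{rem:measure}
We keep this value of $\delta$ from now on. Let $\mu$ be the probability measure on the convex body $\cB\subseteq E_0$ with density proportional to $e^{-\Phi}$, and let $\bE$ denote its expectation. By Lemma \ref{lem:convex}(ii), $\mu$ satisfies a logarithmic Sobolev inequality \cite{BL2000}. Consequently every real $1$-Lipschitz function $f$ on $(\cB,\|\cdot\|_2)$ satisfies
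\begin{equation}\label{eqn:conc}
\mu(|f-\bE f|\ge t)\le2e^{-mt^2/2}.
\end{equation}

The measure $\mu$ is invariant under conjugation by $\cU_0$. It is also invariant under the permutations $x\mapsto hx$ of the blocks, for $h\in G$, because these permutations commute with $\pi$.
\end{remark}

\begin{lemma}\label{lem:interior}
There is $\beta_0\ge\beta_1$, depending only on the presentation, such that for $\beta\ge\beta_0$ we have
\[
\mu(\|v\|\ge\delta/2)\le Cg\,e^{-N}.
\]
\end{lemma}

\begin{proof}
The vector field $ve^{-\Phi(v)}$ has nonnegative outward flux through the boundary of $\cB$, since $\cB$ is convex and contains $0$. The divergence theorem gives
\[
\bE\langle v,\nabla\Phi(v)\rangle\le\dim E_0\le CgN^2 .
\]
On the other hand, Lemma \ref{lem:convex}(ii) gives
\[
\langle v,\nabla\Phi(v)\rangle\ge m\|v\|_2^2-\|\nabla\Phi(0)\|_2\|v\|_2\ge\frac m2\|v\|_2^2-\frac{\|\nabla\Phi(0)\|_2^2}{2m}.
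\]
With Lemma \ref{lem:convex}(iii) we obtain $\bE\|v\|_2^2\le CgN/\beta$.

By the two invariances of $\mu$, the mean $\bE v_a$ is a scalar matrix $c_a1$. Therefore $|c_a|^2gN\le\bE\|v\|_2^2$, and $|c_a|<\delta/4$ once $\beta$ is large.

It remains to bound the $g|S|$ diagonal blocks of the matrices $v_a-\bE v_a$. Take a $\frac14$-net in the unit sphere of $\bC^N$ with at most $9^{2N}$ points. The norm of a block $b$ is at most twice the maximum of $\operatorname{Re}\langle bs,s'\rangle$ over $s,s'$ in the net. Each of these functions is $1$-Lipschitz and has mean zero. By (\ref{eqn:conc}), a given block has norm at least $\delta/4$ with probability at most $2\cdot9^{4N}e^{-m\delta^2/128}$. This is at most $e^{-N}$ for $\beta$ large.
\end{proof}

The purpose of the factor $\det F$ is to let us integrate by parts in all directions of $E$, although $\mu$ lives on $E_0$. Fix a function $\theta:E_0\to[0,1]$ that depends only on $\|v\|$, equals $1$ for $\|v\|\le\delta/2$, vanishes for $\|v\|\ge3\delta/4$, and is $(4/\delta)$-Lipschitz.

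\begin{lemma}\label{lem:ibp}
Let $Y$ be a smooth $\cU$-equivariant vector field on $E$, and let $\operatorname{div}Y$ be its divergence in $E$. Then
\[
\bigl|\,\bE\bigl[\theta\cdot(\operatorname{div}Y-\langle\nabla H,Y\rangle)\bigr]\,\bigr|\le C\sup_{v\in\cB}\|Y(v)\|_2 .
\]
\end{lemma}

\begin{proof}
Let $\cB^o$ be the interior of $\cB$ in $E_0$. The group $\cU_0$ acts freely on $\cU\times\cB^o$ by $(u,v)\mapsto(uu_0^{-1},u_0\cdot v)$. Let $\mathcal Q$ be the quotient manifold, and define $\Psi:\mathcal Q\to E$ by $\Psi[u,v]=u\cdot v$.

The tangent space of $\mathcal Q$ at $[1,v]$ is identified with $\fm\oplus E_0$. There the differential of $\Psi$ is
\[
(\xi,w)\mapsto(d_0+L_v)\xi+w .
\]
Since $\iota$ identifies $E/E_0$ with $\fm$, the determinant of this map is a nonzero constant times $\det F(v)$. So $\Psi$ is a local diffeomorphism. By equivariance, the pull-back of the Lebesgue density of $E$ is a constant multiple of the image in $\mathcal Q$ of the measure $\det F(v)\,du\,dv$, where $du$ is Haar measure.

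We pull back $Y$ and $H$ by $\Psi$, and apply the divergence theorem on $\mathcal Q$ to the compactly supported Lipschitz vector field $\theta e^{-H}\Psi^*Y$. Here $\theta[u,v]=\theta(v)$. No injectivity of $\Psi$ is needed for this. At $[1,v]$, the $E_0$-component of $\Psi^*Y$ is
\[
Y^0=Y-(d_0+L_v)F(v)^{-1}\iota(Y).
\]
All the functions being integrated are $\cU$-invariant. After integrating out $u$, we get
\[
\bE\bigl[\theta\cdot(\operatorname{div}Y-\langle\nabla H,Y\rangle)\bigr]=-\bE\langle\nabla\theta,Y^0\rangle .
\]
Finally, $\|\nabla\theta\|_2\le4/\delta$ almost everywhere, and $\|Y^0\|_2\le C\|Y\|_2$ by Lemma \ref{lem:convex}(i).
\end{proof}

\begin{proposition}\label{prop:finite}
Let $\beta\ge\beta_0$. Let $\psi_G$ be a pointwise limit, along a sequence $N\to\infty$, of the functionals $p\mapsto\bE\tr p(Z,\pi)$, where $p$ runs through the $*$-polynomials in the letters $Z_a$ and $\pi_a$. Then $\psi_G$ is a Connes embeddable law, and its restriction to the letters $Z_a$ is a free Gibbs law with potential $V=\beta V_\Gamma$.
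\end{proposition}

\begin{proof}
For a matrix $A$, let $A_{x}\in M_N(\bC)$ denote its diagonal block at $x\in G$, and let $\tr_N$ be the normalized trace of $M_N(\bC)$. For a fixed polynomial $p$, the function $\tr_N p(Z,\pi)_x$ is bounded and $O(N^{-1/2})$-Lipschitz on $\cB$. Its mean does not depend on $x$, by Remark \ref{rem:measure}. So (\ref{eqn:conc}) shows that, along our sequence,
\begin{equation}\label{eqn:factor}
\tr_N p(Z,\pi)_x\longrightarrow\psi_G(p)\quad\text{in probability, for every }x\in G .
\end{equation}
In particular $\psi_G$ is Connes embeddable.

We now verify (\ref{eqn:SDZ}). Give $Z_a$ the degree $a\in G$ and $Z_a^*$ the degree $a^{-1}$. A monomial of degree $h$ has nonzero blocks only in the positions $(x,xh)$, so its trace vanishes unless $h=e$. Every monomial of $V$ has degree $e$. Hence every monomial of $\cD_aV$ has degree $a^{-1}$.

If $P$ is a monomial whose degree is not $a$, then both sides of (\ref{eqn:SDZ}) vanish. For the right-hand side, note that $P=AZ_aB$ with $A$ and $B$ of degree $e$ would force $P$ to have degree $a$.

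Suppose then that $P$ has degree $a$. Let $Y$ be the vector field that moves $Z_a$ in the direction $P(Z)$ and fixes the other variables. That is, $Y_a=P(Z)\pi_a^*\in\cA$ and $Y_b=0$ for $b\ne a$. This field is $\cU$-equivariant, and $\|Y\|_2=O(\sqrt{gN})$ on $\cB$. We have
\[
\langle\nabla H,Y\rangle=2N\operatorname{Re}\Tr(P\cdot\cD_aV).
\]

To compute the divergence, perturb the block $(x,xa)$ of $Z_a$ by $\zeta\in M_N(\bC)$. An occurrence $P=AZ_aB$ of the letter $Z_a$ changes the same block of $P(Z)$ by $A_x\zeta B_{xa}$. The occurrences of $Z_a^*$ give conjugate-linear maps of $\zeta$, and these have real trace zero. Therefore
\[
\operatorname{div}Y=2N^2\operatorname{Re}\sum_{x\in G}\ \sum_{P=AZ_aB}\tr_N(A_x)\tr_N(B_{xa}).
\]
Apply Lemma \ref{lem:ibp} to $Y$ and to $iY$, and divide by $2gN^2$. The result is
\[
\bE\Bigl[\theta\cdot\Bigl(\frac1g\sum_{x\in G}\ \sum_{P=AZ_aB}\tr_N(A_x)\tr_N(B_{xa})-\tr(P\cdot\cD_aV)\Bigr)\Bigr]=O(N^{-3/2}).
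\]
The expression multiplying $\theta$ is bounded uniformly in $N$, and $\theta\to1$ in probability by Lemma \ref{lem:interior}. In view of (\ref{eqn:factor}), letting $N\to\infty$ gives (\ref{eqn:SDZ}).
\end{proof}

\section{The proofs of Theorem \ref{thm:A} and Corollary \ref{cor:A}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\beta_0$ be as in Lemma \ref{lem:interior}, and write $\Lambda=\Gamma/K$. Since $\Lambda$ is residually finite, $K$ is the intersection of a decreasing sequence of normal subgroups $K_j$ of finite index in $\Gamma$. For each $j$, choose a law $\psi_{\Gamma/K_j}$ as in Proposition \ref{prop:finite}. These laws have a common norm bound, so a subsequence converges to a law $\psi$. Let $\varphi$ be the restriction of $\psi$ to the letters $Z_a$.

By Remark \ref{rem:basic}, $\varphi$ is a Connes embeddable free Gibbs law with potential $\beta V_\Gamma$, and $W^*(\varphi)$ is a II$_1$ factor. By Proposition \ref{prop:entropy}, $\chi(\varphi)>-\infty$.

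Polynomial identities and operator norm bounds pass to limits of laws. So in $W^*(\psi)$ the $\pi_a$ define a unitary representation $\pi$ of $\Gamma$, and $\pi$ is $\delta$-aligned with $(Z_a)$. The trace of $\pi(\gamma)$ is $\lim_j1_{K_j}(\gamma)=1_K(\gamma)$. Hence $\pi(\Gamma)$ generates a trace-preserving copy of $L(\Lambda)$. By Proposition \ref{prop:recover}, this copy lies in the algebra generated by the $Z_a$, which is $W^*(\varphi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
We use the theorem of Connes and Jones \cite{CJ1985} in the following form: the von Neumann algebra of an infinite group with property (T) does not embed into a II$_1$ factor with the Haagerup property. All interpolated free group factors have the Haagerup property.

$1^o$ Take $\Gamma=\Lambda=SL_5(\bZ)$. This group is infinite, finitely presented and residually finite, and it has property (T). It also contains $\mathbb F_2\times\mathbb F_2$. So the factor given by Theorem \ref{thm:A} contains two commuting non-amenable subfactors, and is not solid. The other two assertions follow from the theorem of Connes and Jones.

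$2^o$ For a group $Q$, let $\Lambda_Q=EL_3\bigl((\bZ/2\bZ)[Q]\bigr)$ be the group generated by the elementary matrices $e_{ij}(r)$ over the group ring of $Q$. Ershov and Jaikin-Zapirain \cite{EJ2010} proved that $EL_3$ of any finitely generated unital ring has property (T). This applies to $\Lambda_{\mathbb F_2}$. By a theorem of Shalom \cite{S2000}, every discrete group with property (T) is a quotient of a finitely presented one. Let $\Gamma$ be such a cover of $\Lambda_{\mathbb F_2}$, and fix $\beta\ge\beta_0$ for a presentation (\ref{eqn:pres}) of $\Gamma$.

There are continuum many normal subgroups $L\subseteq\mathbb F_2$ for which $Q=\mathbb F_2/L$ is infinite and residually finite \cite{N1937}. For each of them, $\Lambda_Q$ is an infinite quotient of $\Gamma$. It is residually finite, since the maps onto the groups $\Lambda_{Q_0}$, with $Q_0$ a finite quotient of $Q$, separate its points. Theorem \ref{thm:A} gives a free Gibbs law with potential $\beta V_\Gamma$ whose factor $M_Q$ contains $L(\Lambda_Q)$. No $M_Q$ embeds into an interpolated free group factor.

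It suffices to prove that each stable isomorphism class contains $M_Q$ for only countably many $L$. We use a separability argument, as in \cite{O2004}. Suppose that uncountably many $M_Q$ are corners $p_Q\cN p_Q$ of one II$_\infty$ factor $\cN$ with separable predual. After discarding some of them, we may assume that $\|p_Q\|_2\ge c$ for a fixed $c>0$. Let $\rho_Q$ be the representation of $\Gamma$ in $p_Q\cN p_Q$ that generates $L(\Lambda_Q)$.

Since $L^2(\cN)$ is separable, for every $\varepsilon>0$ we can find $L\neq L'$, with quotients $Q$ and $Q'$, such that
\[
\|p_Q-p_{Q'}\|_2<\varepsilon,\qquad \|\rho_Q(a)-\rho_{Q'}(a)\|_2<\varepsilon\quad(a\in S).
\]
Let $\Gamma$ act on $p_QL^2(\cN)p_{Q'}$ by $\zeta\mapsto\rho_Q(\gamma)\zeta\rho_{Q'}(\gamma)^*$. The vector $p_Qp_{Q'}$ has norm at least $c-\varepsilon$, and each generator moves it by less than $\varepsilon$. For small $\varepsilon$, property (T) provides an invariant vector $\zeta\ne0$.

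Exchanging $L$ and $L'$ if necessary, choose $w\in L'\setminus L$. The elements $e_{12}(f(w-1))$ of $\Lambda_{\mathbb F_2}$, for $f\in\mathbb F_2$, are trivial in $\Lambda_{Q'}$. They have infinitely many distinct images in $\Lambda_Q$, because $Q$ is infinite and $w\notin L$. Every lift $\gamma\in\Gamma$ of one of them satisfies $\rho_Q(\gamma)\zeta=\zeta$. But the left action of $\Lambda_Q$ on $p_QL^2(\cN)$ is contained in a multiple of the regular representation, where nonzero vectors have finite stabilizers. This is a contradiction.
\end{proof}

\section{Non-embeddable laws and the proof of Theorem \ref{thm:B}}

\begin{remark}\label{rem:mip}
We use the theorem of \cite{JNVWY2020} in its synchronous form; see also \cite{GH2024}. There is an algorithm that assigns to every Turing machine integers $n,k\ge2$ and rational weights $c(i,j,a,b)\ge0$, where $1\le i,j\le n$ and $1\le a,b\le k$, with the following property. Given $n$ partitions of unity $(p^i_a)_{1\le a\le k}$ into projections in a matrix algebra, call
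\[
\sum_{i,j,a,b}c(i,j,a,b)\tr(p^i_ap^j_b)
\]
their {\em value}. The supremum of the values, over all matrix sizes, is $1$ if the machine halts. It is at most $1/2$ if the machine does not halt.

In this section, a quantity is called {\em computable} if an algorithm produces it from the description of the machine. It is important that none of these quantities depends on the size of the matrices that achieve a given value.
\end{remark}

\begin{lemma}\label{lem:poly}
There is a computable selfadjoint polynomial with rational coefficients,
\[
W=\lambda(X_1^d+\cdots+X_n^d)+(\text{terms of degree}<d),\qquad\lambda\ge1,\quad d=2k,
\]
and a computable constant $C_0$, such that:

\noindent
(i) $\tr W(A)\ge\sum_i\tr A_i^2-C_0$ for all selfadjoint matrices $A_1,\ldots,A_n$.

\noindent
(ii) If the machine halts, there are selfadjoint matrices with $\|A_i\|\le k$ and $\tr W(A)\le1/32$.

\noindent
(iii) If the machine does not halt, then $\tr W(A)\ge1/4$ for all selfadjoint matrices.
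\end{lemma}

\begin{proof}
Put $\omega(t)=(t-1)\cdots(t-k)$, and let $\ell_1,\ldots,\ell_k$ be the Lagrange interpolation polynomials for the points $1,\ldots,k$. Let $J$ be the selfadjoint part of $\sum c(i,j,a,b)\ell_a(X_i)\ell_b(X_j)$, and put
\[
W=1-J+\lambda\sum_i\omega(X_i)^2 .
\]
Since $\deg J\le2k-2$, this has the required form. For (ii), take projections of value at least $31/32$, and put $A_i=\sum_aa\,p^i_a$.

For real $t$, let $r(t)$ be a point of $\{1,\ldots,k\}$ nearest to $t$. The polynomial $\ell_a-\delta_{a,r}$ vanishes at $r$ and has degree less than $k$. For $r=r(t)$ and $b\ne r$ we have $|t-b|\ge\max(1/2,|t-r|)$. It follows that
\[
|\ell_a(t)-\delta_{a,r(t)}|\le C_1|\omega(t)|\qquad\text{for all real }t,
\]
with $C_1$ computable.

Given selfadjoint matrices $A_i$, let $p^i_a$ be the spectral projection of $r(A_i)$ at $a$, and let $\nu$ be the value of these projections. Put $s^2=\sum_i\tr\omega(A_i)^2$. The Cauchy--Schwarz inequality gives $\tr J(A)\le\nu+C_2(s+s^2)$, with $C_2$ computable. Choose an integer $\lambda$ such that $C_2(s+s^2)\le\frac14+(\lambda-1)s^2$ for all $s\ge0$. Then
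\[
\tr W(A)\ge\tfrac34-\nu+s^2 .
\]
This proves (iii). It also proves (i), because $\nu\le1$ and $\omega(t)^2-t^2$ is bounded below.
\end{proof}

The next proposition is an effective version of the existence of solutions at low temperature. The variance estimate and the moment recursion in its proof are of a standard kind; compare \cite{GM2022}.

\begin{proposition}\label{prop:exist}
There are computable integers $\beta,R\ge1$ with the following property. If the machine halts, then there is a free Gibbs law $\varphi$ with potential $V=\beta W$ such that $\varphi(W)\le1/8$ and $|\varphi(w)|\le R^{\deg w}$ for all monomials $w$.
\end{proposition}

\begin{proof}
Suppose that the machine halts. Take $A$ as in Lemma \ref{lem:poly}(ii), and let $N$ run through the multiples of its size. Let $\mu_N$ be the probability measure with density proportional to $\exp(-N\Tr V)$ on $n$-tuples of selfadjoint $N\times N$ matrices.

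{\em Step 1. The energy is small.} There is a computable $r\in(0,1)$ such that $\tr W(X)\le1/16$ whenever $\|X_i-A_i\otimes1\|\le r$ for all $i$. Normalize Lebesgue measure on selfadjoint matrices by $\int e^{-N\Tr X^2}dX=1$. The norm of this Gaussian matrix tends to $\sqrt2$ in probability. Hence for large $N$ the operator norm ball of radius $2$ has volume at least $1/2$, and the ball of radius $r$ has volume at least $\frac12(r/2)^{N^2}$. Using Lemma \ref{lem:poly}(i), we get
\[
\mu_N(\tr W>1/8)\le\frac{e^{-(\beta-1)N^2/8}\,e^{C_0N^2}}{e^{-\beta N^2/16}\,2^{-n}(r/2)^{nN^2}} .
\]
We choose a computable $\beta$ for which the right-hand side tends to $0$.

{\em Step 2. Typical matrices nearly solve the equation.} For a polynomial $P$ and an index $i$, put
\[
\Delta=\tr(P\cdot\cD_iV)-(\tr\otimes\tr)(\partial_iP).
\]
Let $f$ be a polynomial in normalized traces of monomials, and let $f'$ be its derivative when $X_i$ moves in the direction $P(X)$. Integration by parts gives
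\begin{equation}\label{eqn:ibp2}
\bE[\Delta f]=N^{-2}\,\bE[f'] .
\end{equation}

Take $f=1$ and $P=X_i^{l-d+1}$, with $l\ge d$ even, and sum over $i$. The leading term is $d\beta\lambda\,y$, where $y=\sum_i\bE\tr X_i^l$. By H\"older's inequality, all other terms are bounded by a multiple of $(1+y)^{1-1/l}$, uniformly in $N$. So $y$ is bounded uniformly in $N$. The same is then true of the expectation of every polynomial in normalized traces. Taking $f=\overline\Delta$ in (\ref{eqn:ibp2}) now gives $\bE|\Delta|^2=O(N^{-2})$.

By these bounds, Step 1 and a diagonal argument, we can choose deterministic tuples of matrices whose moments all converge, such that every $\Delta$ tends to $0$ and $\tr W\le1/8$. The limit $\varphi$ is positive and tracial. It satisfies (\ref{eqn:SD}) and $\varphi(W)\le1/8$.

{\em Step 3. The limit is bounded.} Put $a_l=\max_i|\varphi(X_i^l)|$. H\"older's inequality passes to the limit, so $|\varphi(w)|\le a_l^{(\deg w)/l}$ whenever $l$ is even and $\deg w\le l$.

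For even $l\ge d$, apply (\ref{eqn:SD}) to $P=X_i^{l-d+1}$, with an index $i$ at which $a_l$ is attained. This gives
\[
d\beta\lambda\,a_l\le C_3\max(1,a_l)^{1-1/l}+\sum_{j=0}^{l-d}a_j\,a_{l-d-j},
\]
where $C_3$ is computable and independent of $l$. Let $R_0\ge\max(1,C_3)$ be a computable integer. Since $d\beta\lambda\ge2$, we conclude that
\begin{equation}\label{eqn:rec}
a_l\le R_0^l\qquad\text{or}\qquad a_l\le\sum_{j=0}^{l-d}a_j\,a_{l-d-j}.
\end{equation}

We show by induction that $a_l\le R^l/(l+1)^2$ for all even $l$, where $R=8R_0$. The case $l=d$ of (\ref{eqn:rec}) gives $a_l\le R_0^l$ for $l\le d$. This settles those values of $l$, and the first alternative in (\ref{eqn:rec}) is also sufficient for every $l$.

Consider the second alternative. For odd $j$ we have $a_j\le(a_{j-1}a_{j+1})^{1/2}$. So the induction hypothesis gives $a_j\le2R^j/(j+1)^2$ for all $j\le l-d$. The sum in (\ref{eqn:rec}) is then at most
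\[
\frac{56\,R^{l-d}}{(l-d+2)^2}\le\frac{56\,d^2R^{l-d}}{(l+1)^2}\le\frac{R^l}{(l+1)^2},
\]
because $d\ge4$ and $R\ge8$. This completes the induction, and H\"older's inequality gives $|\varphi(w)|\le R^{\deg w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Given a Turing machine, compute $W$, $\beta$ and $R$. Take as unknowns the real and imaginary parts of the numbers $\varphi(w)$, one for each monomial $w$. Impose the bounds $|\varphi(w)|\le R^{\deg w}$ and the following conditions:

\begin{itemize}
\item $\varphi(1)=1$, $\varphi(w^*)=\overline{\varphi(w)}$ and $\varphi(ww')=\varphi(w'w)$ for all monomials $w,w'$;
\item $\varphi(P^*P)\ge0$ for all polynomials $P$ with coefficients in $\mathbb Q+i\mathbb Q$;
\item equation (\ref{eqn:SD}) for $V=\beta W$ and all monomials $P$;
\item $\varphi(W)\le1/8$.
\end{itemize}

This is an effectively enumerable system of polynomial equations and non-strict inequalities with rational coefficients, on a product of compact discs. By compactness, it has no solution if and only if one of its finite subsystems has no solution. Each finite subsystem is decidable, by Tarski's theorem. Hence the set of machines whose system has no solution is recursively enumerable.

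By Proposition \ref{prop:exist}, this set contains no halting machine. The set of all non-halting machines is not recursively enumerable. So there is a non-halting machine whose system has a solution $\varphi$.

This $\varphi$ is a free Gibbs law with potential $V=\beta W$, and $\varphi(V)\le\beta/8$. By Lemma \ref{lem:poly}(iii), every tuple of selfadjoint matrices has $\tr V(A)\ge\beta/4$. This proves (\ref{eqn:gap}), and it shows that $\varphi$ is not a limit of matrix laws.
\end{proof}

\begin{remark}\label{rem:final}
$1^o$ The law in Theorem \ref{thm:B} has polynomial conjugate variables but no matricial microstates. So Connes embeddability cannot be removed from the hypotheses of Proposition \ref{prop:entropy}, or from those of the result of \cite{D2014} quoted in subsection 1.1.

$2^o$ Imposing further constraints of the same kind does not remove the phenomenon. Suppose an algorithm lists, for each potential, additional non-strict polynomial inequalities with rational coefficients in the moments, all valid for the large $N$ limits of typical samples of the matrix model. The law in Proposition \ref{prop:exist} can be chosen to be such a limit. The proof above then produces a law that satisfies (\ref{eqn:gap}) together with all the additional inequalities.
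\end{remark}

\end{document}
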